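\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\rE}{\mathrm E}
\newcommand{\rP}{\mathrm P}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\dd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Local density and Hausdorff gauges of the critical 2D SHF]{Local density and Hausdorff gauges\\ of the critical 2D Stochastic Heat Flow}
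\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Critical 2D Stochastic Heat Flow (SHF) is known to be singular at each fixed time, with its mass on a logarithmically sparse set. We determine its local density up to a convergent error, at all times simultaneously. Almost surely, for every $t>0$, the logarithm of the mean density on the ball $B(x,r)$, as a function of $\log\log\frac1r$, can be coupled with a Brownian motion with drift so that the difference converges. The drift is $+\frac12$ if $x$ is sampled from the SHF and $-\frac12$ if $x$ is sampled from Lebesgue measure. In particular, singularity has no exceptional times. For every gauge function, we decide whether the SHF is absolutely continuous or singular with respect to the associated Hausdorff measure: the boundary is given by Kolmogorov's integral test, and no exact gauge exists. We also compute the logarithmic multifractal spectrum.
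\end{abstract}

\maketitle

\section{Introduction}

The Critical 2D Stochastic Heat Flow (SHF) of Caravenna, Sun and Zygouras \cite{CSZ23} is a measure-valued process which gives a meaning to the equation
\begin{equation}\label{eq:SHE}
\partial_t u=\tfrac12\Delta u+\beta\,u\,\xi ,\qquad t>0,\ x\in\R^2,
\end{equation}
driven by space-time white noise $\xi$. Let $\sZ_t$ be the SHF started from Lebesgue measure. The main theorem of \cite{CSZ25} states that, for each fixed $t>0$, the measure $\sZ_t$ is almost surely singular. In this paper we determine exactly how singular it is. We show that almost surely, \emph{for all $t>0$ at once}:
\begin{itemize}
\item the logarithm of the local density at a typical point is a Brownian motion with drift, up to a convergent error (Theorem~\ref{th:BM});
\item for every gauge function, $\sZ_t$ either lives on a set of zero Hausdorff measure or ignores all sets of $\sigma$-finite Hausdorff measure, according to an explicit criterion (Theorem~\ref{th:gauge});
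\item the points where the density at scale $r$ is $(\log\frac1r)^{\alpha+o(1)}$ form a set with critical gauge $r^2(\log\frac1r)^{(\alpha+1/2)^2/2}$, for every $\alpha\in\R$ (Theorem~\ref{th:spectrum}).
\end{itemize}
We review what is known in Section~\ref{sec:background} and state these results in Section~\ref{sec:results}. They all follow from one estimate on dyadic squares, presented in Section~\ref{sec:dyadic}. Related work is discussed in Section~\ref{sec:related}.

\subsection{Background on the Critical 2D SHF}\label{sec:background}

Write $g_b(y)=(2\pi b)^{-1}\rme^{-|y|^2/2b}$ and $g_b^x=g_b(\cdot-x)$. Let $\cU_A=\ind_A/|A|$ be the uniform density on a set $A\subset\R^2$.

The SHF is a family of random measures $\sZ_{u,t}(\dd y,\dd x)$ on $\R^2\times\R^2$. It depends on a parameter $\vartheta\in\R$, which we fix and omit from the notation. We use the continuous version and the normalisation of Tsai \cite{Tsa24}, for which the mean is $g_{t-u}(x-y)\,\dd y\,\dd x$. This differs from the normalisation of \cite{CSZ23} by deterministic rescalings and a shift of $\vartheta$, which do not affect our results. We set
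\[
\sZ_{u,t}(\psi,\varphi):=\iint\psi(y)\,\sZ_{u,t}(\dd y,\dd x)\,\varphi(x),\qquad \sZ_t:=\sZ_{0,t}(1,\cdot),\qquad s=s(r):=\log\log\tfrac1r .
\]

Three results describe the singularity of $\sZ_t$ at a \emph{fixed} time.
\begin{itemize}
\item Caravenna, Sun and Zygouras \cite[Theorem~1.1]{CSZ25} proved that, almost surely, $\sZ_t(\cU_{B(x,r)})\to0$ as $r\downarrow0$ for Lebesgue a.e.\ $x$.
\item Gu and Tsai \cite[Theorem~1.1]{GT26} proved that, for fixed $x$, the random variable $s^{-1/2}\big(\log\sZ_t(g_{r^2}^x)+(\frac12+o(1))s\big)$ converges in law to a standard Gaussian.
\item Ganguly and Nam \cite[Theorem~1.1]{GN26} proved that, almost surely, the number of balls of radius $r$ needed to capture nearly all the mass of the unit square is $r^{-2}(\log\frac1r)^{-1/2+o(1)}$.
\end{itemize}
Ganguly and Nam also suggest studying the Hausdorff measure with gauge $r^2(\log\frac1r)^{1/2}$, and they leave this question open.

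\subsection{Main results}\label{sec:results}

Given a unit square $Q_0$ with integer vertices, let $\rP_-$ be Lebesgue measure on $Q_0$, and let $\rP_+$ be the restriction of $\sZ_t$ to $Q_0$, normalised to have mass one. Our first theorem is quenched: the SHF is frozen, and the randomness comes from the choice of a point.

\begin{theorem}[Brownian local density]\label{th:BM}
Almost surely, the following holds for every $t>0$. The measure $\sZ_t$ has full support. For each $Q_0$ and each sign $\pm$, there is a coupling of a point $x$ with law $\rP_\pm$ and a standard Brownian motion $W$ such that, with probability one,
\begin{equation}\label{eq:BM}
\log\sZ_t(\cU_{B(x,r)})=W_{s(r)}\pm\tfrac12s(r)+\Xi+O\big((\log\tfrac1r)^{-1/24}\big)\qquad\text{as }r\downarrow0 .
\end{equation}
Here $\Xi$ and the implicit constant are finite random variables that do not depend on $r$.
\end{theorem}

\begin{corollary}[Singularity at all times]\label{th:cor}
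Almost surely, for every $t>0$:
\begin{enumerate}
\item[(i)] $\sZ_t$ is singular with respect to Lebesgue measure.
\item[(ii)] For $\sZ_t$-a.e.\ $x$ (upper sign) and for Lebesgue a.e.\ $x$ (lower sign), the ratio
\[
\frac{\log\sZ_t(\cU_{B(x,r)})\mp\frac12s}{\sqrt{2s\log\log s}}
\]
has upper limit $1$ and lower limit $-1$ as $r\downarrow0$.
\item[(iii)] For $\chi\in(0,1)$, the least number of balls of radius $r$ whose union has $\rP_+$-measure at least $\chi$ is
\[
r^{-2}(\log\tfrac1r)^{-1/2}\exp\big((z_\chi+o(1))\sqrt s\,\big),
\]
where $z_\chi$ is the $\chi$-quantile of the standard Gaussian law.
\end{enumerate}
\end{corollary}

A \emph{gauge} is a continuous non-decreasing function $\fh:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. We denote by $\cH^\fh$ the associated Hausdorff measure, and we define $F_\fh$ by
\[
\fh(r)=r^2\,(\log\tfrac1r)^{1/2}\,\rme^{F_\fh(s(r))}.
\]
Because the error in \eqref{eq:BM} converges, we can treat all gauges, with no further regularity assumption.

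\begin{theorem}[Hausdorff gauges]\label{th:gauge}
For every gauge $\fh$, the quantity $\Lambda_\fh:=\limsup_{s\to\infty}(W_s-F_\fh(s))$ is a.s.\ constant and equals $-\infty$ or $+\infty$. Almost surely, for every $t>0$ and every gauge $\fh$:
\begin{enumerate}
\item[(i)] if $\Lambda_\fh=-\infty$, then $\sZ_t$ gives no mass to Borel sets of $\sigma$-finite $\cH^\fh$-measure;
\item[(ii)] if $\Lambda_\fh=+\infty$, then $\sZ_t$ is carried by a Borel set of zero $\cH^\fh$-measure.
\end{enumerate}
If $F_\fh(s)=\sqrt s\,\omega(s)$ with $\omega$ positive and non-decreasing for large $s$, then case (i) occurs if and only if
\begin{equation}\label{eq:test}
\int^\infty\omega(s)\,\rme^{-\omega(s)^2/2}\,\frac{\dd s}{s}<\infty .
\end{equation}
\end{theorem}

Thus \emph{the SHF has no exact Hausdorff gauge}: in neither case can $\sZ_t$ have a density with respect to $\cH^\fh$. For the gauges
\[
\fh(r)=r^2\,(\log\tfrac1r)^{1/2}\exp\big(\kappa\sqrt{2s\log\log s}\,\big)\qquad(r\text{ small}),
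\]
we get $\sZ_t\perp\cH^\fh$ when $\kappa\le1$ and $\sZ_t\ll\cH^\fh$ when $\kappa>1$. The case $\kappa=0$ is the gauge suggested in \cite{GN26}.

We finally consider atypical points. Put $\fh_\gamma(r):=r^2(\log\frac1r)^\gamma$ for small $r$, and
\[
\mathcal T_t(\alpha):=\Big\{x\in\R^2:\ \lim_{r\downarrow0}\frac{\log\sZ_t(\cU_{B(x,r)})}{s(r)}=\alpha\Big\}.
\]

\begin{theorem}[Logarithmic multifractal spectrum]\label{th:spectrum}
Almost surely, for every $t>0$, every $\alpha\in\R$ and every non-empty open set $O\subset\R^2$,
\[
\cH^{\fh_\gamma}\big(\mathcal T_t(\alpha)\cap O\big)=
\begin{cases}0&\text{if }\gamma<\frac12(\alpha+\frac12)^2,\\[2pt]
\infty&\text{if }\gamma>\frac12(\alpha+\frac12)^2.\end{cases}
\]
\end{theorem}

\subsection{A dyadic estimate}\label{sec:dyadic}

Let $\cD_k$ be the family of half-open dyadic squares of side $2^{-k}$, and let $Q_k(x)\in\cD_k$ be the square containing $x$. We write $3Q$ for the square concentric with $Q$ whose side is three times as long. For a measure $\nu$ and a function $f$, put
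\[
D_k\nu(x):=\nu(\cU_{Q_k(x)}),\qquad \|f\|_A:=\Big(\int\cU_A\,f^2\Big)^{1/2}.
\]
For \emph{any} locally finite $\nu$, the sequence $D_k\nu$ is a martingale under Lebesgue measure on a unit square. We will identify its conditional variances over steps $k\to k'$, where
\[
k':=k+\lfloor2\sqrt k\rfloor+1,\qquad \sigma_k^2:=\frac{k'-k}{k}.
\]
Note that $k=n^2$ gives $k'=(n+1)^2$.

For $Q\in\cD_k$ and a non-negative $f\in L^2(3Q)$, let $d=d_Q(f)$ be the mean of $f$ over $Q$, and define the \emph{defect}
\begin{equation}\label{eq:defect}
\Delta_Q(f):=\big\|\big(|f-d|-k^{-1/5}d\big)_+\big\|_{3Q}+\Big(\big|\,\|f-d\|_Q-\sigma_kd\,\big|-k^{-2/5}d\Big)_+ .
\end{equation}
The defect vanishes when $f/d$ is close to $1$ on $3Q$ and has variance close to $\sigma_k^2$ on $Q$. It is positively homogeneous, and it is Lipschitz for $\|\cdot\|_{3Q}$ with a universal constant. We write $\Delta_Q(\nu):=\Delta_Q(D_{k'}\nu)$ and $d_Q(\nu):=\nu(\cU_Q)$.

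\begin{definition}
A locally finite measure $\nu$ on $\R^2$ is \emph{admissible} if it charges every dyadic square and, for every $Q_0\in\cD_0$ and every $p<\infty$,
\begin{equation}\label{eq:adm}
4^{-k}\sum_{Q\in\cD_k,\ Q\subset Q_0}\Big\{\Delta_Q(\nu)+1\wedge\frac{\Delta_Q(\nu)}{d_Q(\nu)}\Big\}=O(k^{-p})\qquad\text{as }k\to\infty .
\end{equation}
\end{definition}

\begin{theorem}[Dyadic estimate]\label{th:key}
Almost surely, $\sZ_t$ is admissible for every $t>0$.
\end{theorem}

In Section~\ref{sec:det} we show that the conclusions of Section~\ref{sec:results} hold for every admissible measure. Theorem~\ref{th:key} is proved in Section~\ref{sec:key}.

\subsection{Related results}\label{sec:related}

The proofs in \cite{GT26,GN26} approximate the mass of a small ball by a product of independent factors over many scales, an idea developed for sub-critical polymers in \cite{CD24}. We need a factorisation at only one scale at a time, because the martingale $D_k\nu$ links the scales exactly. Moreover, \eqref{eq:adm} is an average over exponentially many squares. It therefore concentrates well enough to survive a union bound over time.

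Several of our tools come from earlier work. The hypercontractive bound of \cite{CSZ25} is an essential input, and we switch off the noise in short time strips as in \cite{DG22,CSZ25}. The control of negative moments is due to Liu and Xie \cite{LX26}, who applied to the SHF a Gaussian convexity property from \cite{AC15,Che23}. Comparing a measure with Hausdorff measures through martingales and invariance principles goes back to work on harmonic measure \cite{Mak89,PUZ89}.

For fractional moments of small balls, see \cite{Hua26,BTZ26}. For the renormalised logarithm of the SHF as a random field, see \cite{B+26}. We do not study the very highest peaks; for polymers in the critical window, see \cite{CNZ26}.

\section{Basic tools}\label{sec:tools}

We fix an integer $T\ge1$ and consider times in $[0,T]$. We write $\|\cdot\|_q$ for the norm of $L^q(\bbP)$. Constants $C$ may depend on $\vartheta$, on $T$ and on the exponents $p,q,\varepsilon$ in use, and on nothing else.

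\subsection{Known properties}

We use the following facts from \cite{CSZ23,CM24,Tsa24}; see also \cite[Section~2]{GT26}.

The SHF is vaguely continuous in its time parameters. Its law is invariant under space-time translations, and $\sZ_{0,\tau}(\psi,\varphi)$ has the same law as $\sZ_{0,\tau}(\varphi,\psi)$. It is the limit in law of rescaled directed polymer partition functions in the critical window. It is also the limit in law of the fundamental solution of \eqref{eq:SHE}, when the noise is mollified in space by a compactly supported kernel and $\beta$ is tuned critically \cite[Proposition~1.5]{Tsa24}. In both approximations the second moments converge \cite{BC98,CSZ19,GQT21}.

Let $\cF_{u,t}$ be the $\sigma$-algebra generated by the flow within $[u,t]$, and $\cF_t:=\cF_{0,t}$. These $\sigma$-algebras are independent for intervals with disjoint interiors. The Chapman--Kolmogorov property gives, for $\psi,\varphi\ge0$ and $0\le v<v+h\le\tau$,
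\begin{equation}\label{eq:off}
\bbE\big[\sZ_{0,\tau}(\psi,\varphi)\,\big|\,\cF_v\vee\cF_{v+h,\tau}\big]=\sZ_{v+h,\tau}\big(\sZ_{0,v}(\psi,\cdot)*g_h,\ \varphi\big).
\end{equation}
We refer to this operation as \emph{switching off the noise} in $[v,v+h]$.

In particular, $u\mapsto\sZ_{0,u}(\psi,g_{T+1-u})$ is a non-negative martingale. By Doob's inequality,
\begin{equation}\label{eq:mass}
\sup_{u\le T}\sZ_u(g_1)<\infty\qquad\text{a.s.}
\end{equation}
The same inequality, with $\psi$ vanishing on a large ball, shows that distant starting points contribute little, uniformly in time. Hence $t\mapsto\sZ_t$ is vaguely continuous.

\subsection{Second moments}

Put $\ell(a):=1+|\log a|$. The next lemma is proved in Appendix~\ref{app:second}.

\begin{lemma}[Cost of switching off the noise]\label{th:second}
Let $\mu$ be a measure on $\R^2$, let $a,b\in(0,1]$ and $\tau\le T$, and put $\nu_u:=\sZ_{0,u}(\mu*g_a,\cdot)$. Let $0\le\varphi\le g_b^z$ and assume $M:=\mu(g^z_{a+\tau+b})<\infty$. Then
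\begin{equation}\label{eq:L2}
\|\nu_\tau(\varphi)\|_2\le C\sqrt{\ell(a)\ell(b)}\;M .
\end{equation}
If $\tau=v+h+v'$ with $v,v'\ge0$ and $0<h\le\kappa:=(a+v)\wedge(b+v')$, then
\begin{equation}\label{eq:gap}
\big\|\nu_\tau(\varphi)-\sZ_{v+h,\tau}(\nu_v*g_h,\varphi)\big\|_2\le C\sqrt{\ell(a)\ell(b)}\;\ell(h)\sqrt{h/\kappa}\;M .
\end{equation}
\end{lemma}

The flat initial condition corresponds to $\mu(\dd y)=\dd y$ and $a=1$. The lemma applies to squares, because $\cU_{Q_n(z)}\le Cg^z_{4^{-n}}$.

We also show in Appendix~\ref{app:second} that, if $\varphi$ is $g_a$ or the uniform density on a square of side $\sqrt a$, then
\begin{equation}\label{eq:var}
\Var\sZ_{0,\tau}(\varphi,1)=\frac{\log(\tau/a)+O(1)}{\log(1/\tau)}\qquad\text{uniformly for }0<\tau^2\le a\le\tau\le\tfrac12 .
\end{equation}

\subsection{Higher and negative moments}

The next two lemmas restate results of \cite{CSZ25} and \cite{LX26} in the form we need. Details are given in Appendix~\ref{app:moments}.

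\begin{lemma}[Higher moments]\label{th:high}
Fix $q\ge2$ and $\varepsilon>0$. Let $\varphi$ be $g_a$ or the uniform density on a square of side $\sqrt a$, with $a\le1$.
\begin{enumerate}
\item[(a)] For $t\le T$, we have $\|\sZ_t(\varphi)\|_q\le Ca^{-\varepsilon}$.
\item[(b)] For $\tau^2\le a\le\tau\le\frac12$ and bounded continuous $\psi$,
\[
\big\|\sZ_{0,\tau}(\varphi,\psi)-\bbE\sZ_{0,\tau}(\varphi,\psi)\big\|_q\le C\,\|\psi\|_\infty\sqrt{\frac{\log(\rme\tau/a)}{\log(1/\tau)}}.
\]
\item[(c)] For $0<b^2\le h\le b/2$, $z\in\R^2$ and any measure $\mu$ with $\mu(g_{2b}^z)<\infty$,
\[
\big\|\sZ_{0,b-h}(\mu*g_h,g_b^z)-\mu(g^z_{2b})\big\|_q\le C\,\mu(g_{2b}^z)\sqrt{\frac{\log(\rme b/h)}{\log(1/b)}}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Negative moments]\label{th:neg}
Let $\psi\ge0$ be continuous, and let $\varphi$ be a Gaussian density or the uniform density on a square. If $X:=\sZ_{0,\tau}(\psi,\varphi)$ has mean one, then $\bbE[X^{-q}]\le\bbE[X^2]^{q(q+1)/2}$ for all $q>0$.
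\end{lemma}

\subsection{Self-averaging}

Over a time interval of length $\tau$, regions at distance much larger than $\sqrt\tau$ evolve almost independently. We will use this three times, in the following form.

\begin{lemma}[Self-averaging]\label{th:avg}
Let $q\ge2$ and $0<\tau\le t\le T$. Let $1\le j\le n$ be integers with $n\sqrt\tau\le2^{-j}$. Consider $N$ distinct squares $P\in\cD_j$, and real functionals $\Phi_P$ on non-negative functions with $|\Phi_P(f)-\Phi_P(\tilde f)|\le\|f-\tilde f\|_{3P}$. Then, for $f:=D_n\sZ_t$,
\[
\Big\|\frac1N\sum_P\big(\Phi_P(f)-\bbE[\Phi_P(f)\,|\,\cF_{t-\tau}]\big)\Big\|_q\le C\big(N^{-1/2}\|f(0)\|_q+2^{-n}\big).
\]
\end{lemma}

\begin{proof}
We may assume $\Phi_P(0)=0$. Put $u=t-\tau$ and switch off the noise in $[u,u+h]$. This replaces $f$ by $f_h:=D_n\sZ_{u+h,t}(\sZ_u*g_h,\cdot)$. By Jensen's inequality, the moments of $f_h(z)$ are bounded by those of $f(0)$. By \eqref{eq:gap}, $f_h(z)\to f(z)$ as $h\downarrow0$ in $L^2$, hence in $L^q$. It is therefore enough to prove the bound for $f_h$, uniformly in $h$.

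Put $L=2^{-j}$. In the Feynman--Kac formula for the mollified equation on $[u+h,t]$, keep only the paths that stay within distance $L$ of their final point. The restricted and unrestricted fundamental solutions are jointly tight as random measures, since their means are locally bounded. A subsequential limit couples $\sZ_{u+h,t}$ with a measure $\sZ'\le\sZ_{u+h,t}$ having two properties:
\begin{itemize}
\item the restrictions of $\sZ'$ to sets $\R^2\times A_i$ are independent whenever the $A_i$ are at mutual distance more than $3L$, because before the limit they use disjoint parts of the noise;
\item $\bbE(\sZ_{u+h,t}-\sZ')(\R^2,\dd x)\le4\rme^{-L^2/4\tau}\dd x\le4\rme^{-n^2/4}\dd x$, by the Brownian exit bound and Fatou's lemma.
\end{itemize}
We take this pair independent of $\cF_u$ and set $f':=D_n\sZ'(\sZ_u*g_h,\cdot)\le f_h$. By Cauchy--Schwarz and Lemma~\ref{th:high}(a),
\[
\bbE\big[(f_h-f')(z)^q\big]\le\big(4\rme^{-n^2/4}\big)^{1/2}\,\bbE\big[f(0)^{2q-1}\big]^{1/2}\le C2^{-qn}.
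\]
So replacing $f_h$ by $f'$ costs at most $C2^{-n}$.

Split the squares $P$ into $49$ classes according to their position modulo $7$. Within a class, the variables $\Phi_P(f')$ are conditionally independent given $\cF_u$, and $\|\Phi_P(f')\|_q\le\|f(0)\|_q$. The Marcinkiewicz--Zygmund inequality bounds their centred sum in $L^q$ by $C\sqrt N\|f(0)\|_q$.
\end{proof}

\section{Proofs of the main results}\label{sec:det}

In this section we assume Theorem~\ref{th:key}. It then suffices to prove the statements of Section~\ref{sec:results} with $\sZ_t$ replaced by a fixed admissible measure $\nu$. Such a measure has full support by definition. We work in one square $Q_0\in\cD_0$ and abbreviate $D_k=D_k\nu$, $\Delta_Q=\Delta_Q(\nu)$ and $d_Q=d_Q(\nu)$.

\subsection{Reduction to a martingale}

Call $Q\in\cD_k$ \emph{regular} if $\Delta_Q\le k^{-2}d_Q$. In that case, the function $X:=D_{k'}/d_Q-1$ satisfies
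\begin{equation}\label{eq:regular}
\big\|(|X|-k^{-1/5})_+\big\|_{3Q}\le k^{-2},\qquad\|X\|_{3Q}\le2k^{-1/5},\qquad\|X\|_Q^2=\sigma_k^2+O(k^{-13/20}).
\end{equation}
Let $E_k$ be the union of the irregular squares of $\cD_k$ in $Q_0$ and of the set
\[
J_k:=\big\{x\in Q_0:\ |D_i(x)/D_k(x)-1|>2k^{-1/5}\text{ for some }k\le i\le k'\big\}.
\]
Put $E:=\limsup_kE_k$.

\begin{lemma}\label{th:exc}
The set $E$ is null for Lebesgue measure, for $\nu$, and for every $\cH^{\fh_\gamma}$. For $x\in Q_0\setminus E$, if $2^{-k-1}\le r<2^{-k}$ and $n^2\le k<(n+1)^2$, then as $r\downarrow0$
\begin{equation}\label{eq:ball}
\log\nu(\cU_{B(x,r)})=\log D_k(x)+O(n^{-2/5})=\log D_{n^2}(x)+O(n^{-2/5}).
\end{equation}
\end{lemma}

\begin{proof}
If $Q$ is irregular, then $|Q|\le k^2|Q|\,(1\wedge\frac{\Delta_Q}{d_Q})$ and $\nu(Q)\le k^2|Q|\Delta_Q$.

Let $Q$ be regular. Under the uniform law on $Q$, the sequence $(|D_i/d_Q-1|-k^{-1/5})_+$ is a submartingale in $i\ge k$. Doob's inequality gives
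\[
|J_k\cap Q|\le9k^{2/5}|Q|\,(\Delta_Q/d_Q)^2 .
\]
Since $J_k$ is a union of squares of $\cD_{k'}$, Cauchy--Schwarz then gives
\[
\nu(J_k\cap Q)=d_Q\int_{J_k\cap Q}(1+X)\le Ck^{1/5}|Q|\Delta_Q .
\]
By \eqref{eq:adm}, we obtain $|E_k|+\nu(E_k)=O(k^{-p})$ for every $p$. The squares of $\cD_{k'}$ that make up $E_k$ have total $\fh_\gamma$-weight $O(k^\gamma|E_k|)$, which is also summable. This proves the first claim.

Now let $x\notin E$ and let $k$ be large, so that $Q=Q_k(x)$ is regular. The ball $B(x,r)$ lies in $3Q$. It can be enclosed between two unions of squares of $\cD_{k'}$ in $3Q$, each of area $(1+O(2^{k-k'}))\pi r^2$. For either union $A$ we have $|\nu(\cU_A)/d_Q-1|\le\|X\|_A\le C\|X\|_{3Q}$. This gives the first equality in \eqref{eq:ball}. The second holds because $x\notin J_{n^2}$.
\end{proof}

For $n\ge32$, put $X_n:=D_{(n+1)^2}/D_{n^2}-1$ and $\hat X_n:=X_n\ind_{\{|X_n|\le2n^{-2/5}\}}$, so that $|\hat X_n|\le\frac12$. For $x$ with law $\rP_\pm$, define
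\[
\xi_n:=\begin{cases}\log(1+\hat X_n(x))&\text{if $Q_{n^2}(x)$ is regular},\\ \pm\frac1n+\epsilon_n\sqrt{2/n}&\text{otherwise},\end{cases}
\qquad S_n:=\sum_{32\le j<n}\xi_j .
\]
Here the $\epsilon_n$ are fair signs. Under $\rP_+$ we take them i.i.d.\ and independent of $x$. Under $\rP_-$ we let $\epsilon_n$ record whether $x$ is in the left or the right half of $Q_{n^2}(x)$. Let $\cG_n$ be generated by $Q_{n^2}(x)$ and $(\epsilon_j)_{j<n}$. By construction,
\begin{equation}\label{eq:const}
\text{for }x\notin E,\qquad\log D_{n^2}(x)-S_n\ \text{ is eventually constant.}
\end{equation}

We claim that, with deterministic error bounds,
\begin{equation}\label{eq:incr}
|\xi_n|\le Cn^{-2/5},\qquad\rE_\pm[\xi_n|\cG_n]=\pm\tfrac1n+O(n^{-13/10}),\qquad\rE_\pm[\xi_n^2|\cG_n]=\tfrac2n+O(n^{-13/10}).
\end{equation}
This is clear on irregular squares. On a regular square $Q$, the function $X_n$ has Lebesgue mean zero, and \eqref{eq:regular} gives $\|X_n-\hat X_n\|_Q\le6n^{-4}$. Hence the Lebesgue means over $Q$ of $\hat X_n$, $\hat X_n^2$ and $|\hat X_n|^3$ are respectively
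\[
O(n^{-4}),\qquad\tfrac2n+O(n^{-13/10}),\qquad O(n^{-7/5}).
\]
Expanding $\log(1+y)=y-\frac12y^2+O(|y|^3)$ proves \eqref{eq:incr} for $\rP_-$. Under $\rP_+$ the next square is chosen with the extra weight $1+X_n$, which equals $1+\hat X_n$ wherever $\xi_n\ne0$. We conclude from $(1+y)\log(1+y)=y+\frac12y^2+O(|y|^3)$.

Finally, put $s_n:=s(2^{-n^2})=2\log n+\log\log2$, so that $s_{n+1}-s_n=\frac2n+O(n^{-2})$.

\subsection{Brownian local density}

\begin{proof}[Proof of Theorem~\ref{th:BM}]
Let $\zeta_n:=\xi_n-\rE_\pm[\xi_n|\cG_n]$. By \eqref{eq:incr}, for some finite random variable $\Xi'$,
\begin{equation}\label{eq:drift}
S_n=\sum_{32\le j<n}\zeta_j\pm\tfrac12s_n+\Xi'+O(n^{-3/10}).
\end{equation}
We use Skorokhod's embedding \cite[Theorem~A.1]{HH80}. To prevent the errors in the clock from accumulating, we use a fresh Brownian motion for each block $2^i\le n<2^{i+1}$.

Let $(W^i)_{i\ge5}$ be independent Brownian motions. We generate the squares $Q_{n^2}(x)$ and the signs recursively. Given the past, $\zeta_n$ has a centred law with finite support. For $n$ in block $i$, we realise it as $W^i(T^i_{n+1})-W^i(T^i_n)$, where the $T^i_n$ are randomised stopping times and $T^i_{2^i}=0$. Using extra randomness, we then sample $(Q_{(n+1)^2}(x),\epsilon_n)$ from its conditional law given $\zeta_n$ and $\cG_n$. The resulting nested squares determine a point $x$ with law $\rP_\pm$.

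The duration $T^i_{n+1}-T^i_n$ has conditional mean $\rE_\pm[\zeta_n^2|\cG_n]=s_{n+1}-s_n+O(n^{-13/10})$. Its conditional second moment is at most $C\,\rE_\pm[\zeta_n^4|\cG_n]\le Cn^{-9/5}$. By Doob's inequality, the random variable
\[
\max_{2^i\le n\le2^{i+1}}\big|T^i_n-(s_n-s_{2^i})\big|
\]
has $L^2$ norm $O(2^{-3i/10})$. By Borel--Cantelli, a.s.\ it is at most $2^{-i/5}$ for all large $i$. Likewise, for all large $i$, the oscillation of $W^i$ on any subinterval of $[0,3]$ of length $2^{-i/5}$ is at most $2^{-i/12}$. Since $s_{2^{i+1}}-s_{2^i}=\log4$, we get, for all large $i$,
\begin{equation}\label{eq:block}
\max_{2^i\le n\le2^{i+1}}\Big|\sum_{2^i\le j<n}\zeta_j-W^i(s_n-s_{2^i})\Big|\le2^{-i/12}.
\end{equation}

Define $W$ by running an independent Brownian motion on $[0,s_{32}]$ and then concatenating the paths $W^i|_{[0,\log4]}$. This is a standard Brownian motion. Summing \eqref{eq:block} over the blocks, we see that $\sum_{j<n}\zeta_j-W_{s_n}$ converges, with remainder $O(n^{-1/12})$. The oscillation of $W$ on $[s_n,s_{n+1}]$ is also $O(n^{-1/12})$. Together with \eqref{eq:ball}, \eqref{eq:const} and \eqref{eq:drift}, this proves \eqref{eq:BM}, because $n^2\asymp\log\frac1r$.
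\end{proof}

\begin{proof}[Proof of Corollary~\ref{th:cor}]
By \eqref{eq:BM}, the local density tends to $\infty$ at $\nu$-a.e.\ point and to $0$ at Lebesgue a.e.\ point. This gives (i). Part (ii) is the law of the iterated logarithm for $W$.

For (iii), take $2^{-k-1}\le r<2^{-k}$. Replacing balls by squares of $\cD_k$ changes the least number by a bounded factor. Fix $z\in\R$ and call a square $Q\subset Q_0$ heavy if $\log d_Q\ge\frac s2-z\sqrt s$. There are at most $\nu(Q_0)4^k\rme^{-s/2+z\sqrt s}$ heavy squares. By \eqref{eq:BM} and \eqref{eq:ball}, their total $\rP_+$-measure tends to the probability that a standard Gaussian is at most $z$. Taking $z>z_\chi$ gives the upper bound.

Now take $z'<z<z_\chi$. Any $4^k\rme^{-s/2+z'\sqrt s}$ squares that are not heavy have total mass at most $\rme^{(z'-z)\sqrt s}=o(1)$. So no family of that size has $\rP_+$-measure at least $\chi$, which gives the lower bound.
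\end{proof}

\subsection{Hausdorff gauges}

\begin{proof}[Proof of Theorem~\ref{th:gauge}]
The tail $\sigma$-algebra of $W$ is trivial, so $\Lambda_\fh$ is a.s.\ constant. By the Cameron--Martin theorem, the law of $W_s+s\wedge1$ is equivalent to that of $W$. Thus $\Lambda_\fh=\Lambda_\fh+1$, which forces $\Lambda_\fh=\pm\infty$. In particular, $\Lambda_\fh=-\infty$ if and only if a.s.\ $W_s<F_\fh(s)$ for all large $s$. The criterion \eqref{eq:test} is then Kolmogorov's test \cite{IM65}.

The oscillation of $W$ on $[s,s+C\rme^{-s}]$ tends to zero as $s\to\infty$. Hence \eqref{eq:BM} shows that, for each fixed $c>0$ and $\nu$-a.e.\ $x$,
\begin{equation}\label{eq:density}
\limsup_{r\downarrow0}\ \log\frac{\nu(B(x,cr))}{\fh(r)}=\Lambda_\fh .
\end{equation}
We conclude by the covering argument of Rogers and Taylor \cite{RT61}.

Suppose $\Lambda_\fh=-\infty$ and fix $\varepsilon>0$. The closed sets
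\[
G_j:=\{x:\ \nu(B(x,2r))\le\varepsilon\fh(r)\text{ for all }r<1/j\}
\]
increase to a set of full $\nu$-measure. A set of diameter $\delta<1/j$ that meets $G_j$ has mass at most $\varepsilon\fh(\delta)$. Therefore $\nu(A\cap G_j)\le\varepsilon\cH^\fh(A)$ for every Borel set $A$. Letting $j\to\infty$ and then $\varepsilon\to0$ proves (i).

Suppose $\Lambda_\fh=+\infty$. Let $G\subset Q_0$ be the Borel set where \eqref{eq:density} holds with $c=\frac1{10}$. For $\varepsilon\in(0,1)$, each $x\in G$ is the centre of a ball of radius $r<\varepsilon$ with $\fh(10r)\le\varepsilon\nu(B(x,r))$. By Vitali's lemma, there are disjoint balls $B(x_i,r_i)$ of this kind such that the balls $B(x_i,5r_i)$ cover $G$. Then $\sum_i\fh(10r_i)\le\varepsilon\nu(3Q_0)$. Hence $\cH^\fh(G)=0$, which proves (ii).
\end{proof}

\subsection{The multifractal spectrum}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
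We use the variables $\xi_n$ defined for $\rP_-$, so that $S_n$ is a function of $Q_{n^2}(x)$. By Lemma~\ref{th:exc} and \eqref{eq:const}, we may replace $\mathcal T_t(\alpha)\cap Q_0$ by $\mathcal T:=\{x\in Q_0:S_n/s_n\to\alpha\}$.

Put $\lambda:=\alpha+\frac12$; in this proof, constants may depend on $\alpha$. By \eqref{eq:incr}, the mean-one martingale
\[
M_n:=\prod_{32\le j<n}\frac{\rme^{\lambda\xi_j}}{\rE_-[\rme^{\lambda\xi_j}|\cG_j]}
\]
satisfies
\begin{equation}\label{eq:tilt}
\log M_n=\lambda S_n-\tfrac12(\lambda^2-\lambda)s_n+O(1)=\lambda(S_n-\alpha s_n)+\tfrac12\lambda^2s_n+O(1).
\end{equation}

Let $\gamma<\gamma'<\lambda^2/2$. Every point of $\mathcal T$ belongs to $A_n:=\{M_n\ge\rme^{\gamma's_n}\}$ for all large $n$. The set $A_n$ is a union of squares of $\cD_{n^2}$, and $|A_n|\le\rme^{-\gamma's_n}$. These squares have total $\fh_\gamma$-weight $O(\rme^{(\gamma-\gamma')s_n})\to0$. So each set $\bigcap_{n\ge N}A_n$ is $\cH^{\fh_\gamma}$-null, and hence so is $\mathcal T$.

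Let $\gamma>\gamma'>\lambda^2/2$. The measures $M_n\,\dd x$ converge weakly to a probability measure $\rP^\lambda$. Since $M_n\le\exp(Cn^{3/5})$, it gives no mass to the sides of dyadic squares. Thus it has density $M_n$ on $\cG_n$, and it charges every dyadic square in $Q_0$. Under $\rP^\lambda$, by \eqref{eq:incr}, the variable $\xi_n$ has conditional mean $2\alpha/n+O(n^{-13/10})$ and conditional variance $O(1/n)$. As $\sum_n(ns_n^2)^{-1}<\infty$, the martingale law of large numbers gives $\rP^\lambda(\mathcal T)=1$.

The ratios $M_{n+1}/M_n$ are bounded. So, by \eqref{eq:tilt}, each $x\in\mathcal T$ satisfies $\rP^\lambda(Q_k(x))\le4^{-k}k^{\gamma'}$ for all large $k$. If $O$ meets $Q_0$, we can choose $A\subset\mathcal T\cap O$ with $\rP^\lambda(A)>0$ on which this bound holds beyond a fixed level. A set of small diameter $\delta\in[2^{-k-1},2^{-k})$ meets at most four squares of $\cD_k$, so its intersection with $A$ has $\rP^\lambda$-measure $O(\fh_{\gamma'}(\delta))$. Hence $\cH^{\fh_{\gamma'}}(A)>0$, and therefore $\cH^{\fh_\gamma}(A)=\infty$.
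\end{proof}

\section{Proof of Theorem~\ref{th:key}}\label{sec:key}

\subsection*{Overall strategy}

It suffices to consider $Q_0=[0,1)^2$, times $t\in[1/T,T]$, and one exponent $p\ge1$ at a time. Throughout this section $k$ is large, and
\[
r:=2^{-k},\qquad\tau:=2^{-k},\qquad a:=2^{-200k}.
\]
Thus the side $r$ of a square in $\cD_k$ is much smaller than the diffusive length $\sqrt\tau$. The core of the proof is a bound on the expected defect which is uniform over rough initial data.

\begin{proposition}[Expected defect]\label{th:local}
Let $Q\in\cD_k$ have centre $x$. Let $\mu$ be a measure with
\begin{equation}\label{eq:mu}
\mu(g_\tau^x)=1,\qquad\mu(g_{4\tau}^x)\le2^k,
\end{equation}
and put $\nu_u:=\sZ_{0,u}(\mu*g_a,\cdot)$. Then, for every $p$, uniformly in $\mu$ and $Q$,
\[
\bbE\,\Delta_Q(\nu_\tau)\le Ck^{-p},\qquad\bbE\Big[1\wedge\frac{\Delta_Q(\nu_\tau)}{d_Q(\nu_\tau)}\Big]\le Ck^{-p}.
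\]
\end{proposition}

We proceed in five steps, of which the first three prove the proposition.
\begin{itemize}
\item In Step~1 we show that, shortly before time $\tau$, the smoothed profile near $Q$ is close to a random constant $c$.
\item In Step~2 we deduce that $D_{k'}\nu_\tau$ is close to $cY$, for a stationary field $Y$.
\item In Step~3 we estimate the defect of functions close to $Y$.
\item In Step~4 we control the dependence of $\sZ_t$ on time.
\item In Step~5 we combine the proposition with self-averaging.
\end{itemize}

In Steps 1--3 we use the parameters
\[
A:=2p+20,\qquad\rho:=k^{-3}r,\qquad h:=k^{-A}r^2,\qquad v:=\tau-\rho^2-2h,\qquad\eta:=k^{-9/20}.
\]
We also need an elementary comparison. If $|z-x|\le k^{-2}\sqrt b$ and $|b'/b-1|\le k^{-3}$, then
\begin{equation}\label{eq:gauss}
|g_{b'}^z-g_b^x|\le Ck^{-1}g_b^x+C\rme^{-k^2/8}g_{4b}^x .
\end{equation}
Indeed, the ratio of the two kernels is $1+O(1/k)$ on $B(x,k\sqrt b)$, while outside this ball both are at most $C\rme^{-k^2/8}g^x_{4b}$. Taking $b=\tau$ and using \eqref{eq:mu}, we get
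\begin{equation}\label{eq:M}
\mu(g^z_{b'})=1+O(1/k)\qquad\text{whenever }|z-x|\le kr\text{ and }|b'-\tau|\le k^7r^2 .
\end{equation}
Consequently, whenever we apply Lemma~\ref{th:second} to $\nu$ below, we have $M\le2$. All the factors $\ell(\cdot)$ will be $O(k)$.

\subsection{Step 1: flatness of the profile}

We construct an $\cF_v$-measurable variable $c\ge0$, with $\bbE c\le2$, such that
\begin{equation}\label{eq:flat}
e(z):=\big(|\nu_v(g_h^z)-c|-\eta c\big)_+\qquad\text{satisfies}\qquad\int g_{r^2}^x(z)\,\bbE e(z)\,\dd z\le Ck^{3-A/2}.
\end{equation}
Let $b_i:=2^ih$, and let $I=O(\log k)$ be the first index with $b_I\ge k^6r^2$. Define
\[
V_i(z):=\nu_{v+h-b_i}(g^z_{b_i})\quad(0\le i\le I),\qquad c:=V_I(x).
\]
Then $V_0(z)=\nu_v(g_h^z)$. For $|z-x|\le kr$ we have $\bbE V_i(z)\le2$, by \eqref{eq:M}.

Fix such a point $z$ and an index $i<I$. The passage from $V_{i+1}$ to $V_i$ takes place over a time interval of length $b_i$. Switch off the noise in the initial part of this interval, of length $k^{-A}b_i$, and call the result $\tilde V_i$. By \eqref{eq:gap},
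\[
\|V_i-\tilde V_i\|_2\le Ck^{2-A/2}.
\]
By Lemma~\ref{th:high}(c), for every $q\ge2$,
\[
\bbE\big[|\tilde V_i-V_{i+1}|^q\,\big|\,\cF_{v+h-b_{i+1}}\big]\le C\Big(\frac{\log k}{k}\Big)^{q/2}V_{i+1}^q .
\]
Put $\eta':=k^{-12/25}$. We use the bound $(y-w)_+\le y^qw^{1-q}$ with $y=|\tilde V_i-V_{i+1}|$, $w=\eta'V_{i+1}$ and $q$ large. This gives
\[
|V_i-V_{i+1}|\le\eta'V_{i+1}+e_i,\qquad\text{with }e_i\ge0\text{ and }\bbE e_i\le Ck^{2-A/2}.
\]
Since $I\eta'\to0$, iteration yields $|V_0-V_I|\le2I\eta'V_I+2\sum_ie_i$.

Next, \eqref{eq:gauss} with $b=b'=b_I$ gives
\[
|V_I(z)-c|\le Ck^{-1}c+C\rme^{-k^2/8}\,\nu_{v+h-b_I}(g^x_{4b_I}),
\]
and the last factor has mean at most $2$ by \eqref{eq:M}. As $I\eta'+k^{-1}=o(\eta)$, we obtain $\bbE e(z)\le Ck^{3-A/2}$ for $|z-x|\le kr$.

For $|z-x|>kr$, we use $e\le V_0+c$ and $g_{r^2}^x(z)\le2\rme^{-k^2/4}g^x_{2r^2}(z)$. By \eqref{eq:M}, this region contributes at most $C\rme^{-k^2/4}$ to the integral. This proves \eqref{eq:flat}.

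\subsection{Step 2: factorisation}

Note that $v+2h=\tau-\rho^2$. Define the functions
\[
\begin{aligned}
f&:=D_{k'}\nu_\tau,&\qquad\tilde f&:=D_{k'}\sZ_{\tau-\rho^2,\tau}(\nu_v*g_{2h},\cdot),\\
Y&:=D_{k'}\sZ_{\tau-\rho^2,\tau}(1,\cdot),&R&:=D_{k'}\sZ_{\tau-\rho^2,\tau}(e*g_h,\cdot).
\end{aligned}
\]
By \eqref{eq:gap} with $\kappa\ge\rho^2$, we have $\bbE\|f-\tilde f\|_{3Q}\le Ck^{5-A/2}$.

The definition of $e$ gives $|\nu_v*g_{2h}-c|\le\eta c+e*g_h$. Since the flow is linear and positive,
\[
|\tilde f-cY|\le\eta\,cY+R .
\]
Apply \eqref{eq:L2} conditionally on $\cF_v$, with initial measure $e(y)\,\dd y$. For $z\in3Q$ this gives
\[
\bbE[R(z)^2|\cF_v]^{1/2}\le Ck\int e\,g^z_{h+\rho^2+4^{-k'}}\le Ck^7\int e\,g_{r^2}^x .
\]
Hence $\bbE\|R\|_{3Q}\le Ck^{10-A/2}=Ck^{-p}$, by \eqref{eq:flat}.

Projecting $\tilde f$ pointwise onto the interval $[(1-\eta)cY,(1+\eta)cY]$, we obtain a function $\hat f$ with
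\begin{equation}\label{eq:factor}
|\hat f-Y|\le\eta Y,\qquad\bbE\|f-c\hat f\|_{3Q}\le Ck^{-p}.
\end{equation}

\subsection{Step 3: the stationary factor}

By time reversal, Lemma~\ref{th:high}(b) and \eqref{eq:var}, for every $q$,
\begin{equation}\label{eq:Y}
\|Y(z)-1\|_q\le Ck^{-1/4},\qquad\Var Y(z)=\sigma_k^2+O(k^{-1}\log k).
\end{equation}
The field $Y$ has the law of $D_{k'}\sZ_{\rho^2}$. We apply Lemma~\ref{th:avg} over the whole time interval $[0,\rho^2]$, with $n=k'$ and $j=k+\lceil\log_2k\rceil$. There are $N\ge k^2$ squares $P\in\cD_j$ in $Q$. We use two Lipschitz functionals: the means over $P$ of $Y$ and of $(Y-1)^2\wedge1$. The truncation error is at most $|Y-1|^8$, which is $O(k^{-2})$ in $L^q$. We find
\[
\|d_Q(Y)-1\|_q\le Ck^{-1},\qquad\big\|\,\|Y-1\|_Q^2-\sigma_k^2\,\big\|_q\le Ck^{-1}\log k .
\]
Since $\sigma_k\ge k^{-1/4}$ and $q$ is arbitrary, the event
\[
\mathcal A:=\big\{\|Y\|_{3Q}\le2,\quad|d_Q(Y)-1|\le\eta,\quad\big|\|Y-1\|_Q-\sigma_k\big|\le\eta\big\}
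\]
has probability at least $1-Ck^{-2p}$.

On $\mathcal A$ we have $\|\hat f-Y\|_Q\le6\eta$, so $\hat d:=d_Q(\hat f)$ satisfies $|\hat d-1|\le7\eta$. It follows that
\[
\big|\|\hat f-\hat d\|_Q-\sigma_k\hat d\big|\le21\eta\le k^{-2/5}\hat d,\qquad|\hat f-\hat d|\le2|Y-1|+8\eta .
\]
In particular, the second term of \eqref{eq:defect} vanishes on $\mathcal A$. In all cases,
\[
\Delta_Q(\hat f)\le\Gamma:=\big\|\big(2|Y-1|-\tfrac12k^{-1/5}\big)_+\big\|_{3Q}+C\|Y\|_{3Q}\ind_{\mathcal A^c}.
\]
By \eqref{eq:Y} with $q$ large and Cauchy--Schwarz, $\bbE\Gamma\le Ck^{-p}$. The variable $\Gamma$ depends only on $Y$, so it is independent of $c$. Since $\Delta_Q$ is homogeneous and Lipschitz, \eqref{eq:factor} gives
\[
\bbE\Delta_Q(f)\le\bbE c\;\bbE\Gamma+C\,\bbE\|f-c\hat f\|_{3Q}\le Ck^{-p}.
\]
This is the first bound of Proposition~\ref{th:local}.

For the second bound, let $d=d_Q(\nu_\tau)$. We have $\bbE d=1+O(1/k)$ by \eqref{eq:M}, and $\bbE d^2\le Ck^2$ by \eqref{eq:L2}. Lemma~\ref{th:neg} gives $\bbE[1/d]\le Ck^2$. Since $1\wedge y\le\sqrt y$,
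\[
\bbE\big[1\wedge(\Delta_Q(f)/d)\big]\le\big(\bbE\Delta_Q(f)\;\bbE[1/d]\big)^{1/2}\le Ck^{1-p/2}.
\]
As $p$ is arbitrary, Proposition~\ref{th:local} is proved.\qed

\subsection{Step 4: dependence on time}

\begin{lemma}\label{th:time}
Almost surely, for all large $n$, all $P\in\cD_n$ contained in $3Q_0$, and all $t,t'\in[0,T]$ with $|t-t'|\le2^{-24n}$,
\begin{equation}\label{eq:time}
2^{-n/20}\le\sZ_t(\cU_P)\le2^{n/20},\qquad|\sZ_t(\cU_P)-\sZ_{t'}(\cU_P)|\le2^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that, for $n\ge4$, $q\ge2$ and $0\le t<t+\delta\le T$,
\begin{equation}\label{eq:holder}
\|\sZ_{t+\delta}(\cU_P)-\sZ_t(\cU_P)\|_q\le C2^n\delta^{1/4}.
\end{equation}
For $\delta\ge2^{-3n}$ this follows from Lemma~\ref{th:high}(a). Otherwise, let $j\ge n$ be the largest integer with $2^{-j}\ge\delta^{1/3}$. Then $j\sqrt\delta\le2^{-j}$. Apply Lemma~\ref{th:avg}, with both levels equal to $j$, to the means over the $4^{j-n}$ squares of $\cD_j$ in $P$. With Lemma~\ref{th:high}(a), this gives
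\[
\|\sZ_{t+\delta}(\cU_P)-\sZ_t(\cU_P*g_\delta)\|_q\le C2^{n-j}2^{j/4}.
\]
Moreover, $|\cU_P*g_\delta-\cU_P|\le4^n\exp(-\operatorname{dist}(\cdot,\partial P)^2/2\delta)$. Therefore
\[
\|\sZ_t(\cU_P*g_\delta-\cU_P)\|_q\le C2^{j/4}\sum_{P'\in\cD_j}4^{-j}\sup_{P'}|\cU_P*g_\delta-\cU_P|\le C2^{n-j}2^{j/4}.
\]
These two bounds prove \eqref{eq:holder}.

By Kolmogorov's criterion, for $q>8$ the $\frac18$-H\"older constant of $t\mapsto\sZ_t(\cU_P)$ over rational times has $L^q$ norm at most $C2^n$. By Borel--Cantelli, for all large $n$ it is at most $4^n$ for every $P\in\cD_n$ in the larger square $5Q_0$. This gives the second bound in \eqref{eq:time} at rational times.

Next, \eqref{eq:L2} and Lemma~\ref{th:neg} give $\bbE[\sZ_t(\cU_P)^{-q}]\le(Cn)^{q(q+1)/2}$. Together with Lemma~\ref{th:high}(a), this shows that $\sZ_t(\cU_P)\in[2^{-n/30},2^{n/30}]$ except with probability $O(2^{-30n})$. A union bound over $P\subset5Q_0$ and $t\in2^{-24n}\mathbb Z\cap[0,T]$, followed by the second bound, gives the first bound at rational times.

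It remains to pass to all times. By the upper bound, the open $2^{-n}$-neighbourhood of any side of a dyadic square in $3Q_0$ has mass $O(2^{-n/2})$, uniformly over rational times. By vague continuity, the same holds at all times. So these sides never carry mass, and each map $t\mapsto\sZ_t(\cU_P)$ is continuous. Hence \eqref{eq:time} extends to all $t,t'$.
\end{proof}

In particular, almost surely, $\sZ_t$ charges every dyadic square at every time.

\subsection{Step 5: conclusion}

Put $\delta_k:=2^{-k/20}$. For $Q\in\cD_k$, define
\[
\Psi_Q:=\Delta_Q+1\wedge\frac{\Delta_Q}{d_Q\vee\delta_k},\qquad\overline\Psi_k(t):=4^{-k}\sum_{Q\in\cD_k,\ Q\subset Q_0}\Psi_Q(\sZ_t).
\]
The functional $\Psi_Q$ is $C\delta_k^{-1}$-Lipschitz for $\|\cdot\|_{3Q}$. Fix $t\in[1/T,T]$ and put $u:=t-\tau-a$. We claim that
\begin{equation}\label{eq:fixed}
\bbP\Big(\overline\Psi_k(t)>Ck^{-p}\big(1+\sZ_u(g_1)\big)\Big)\le C2^{-60k}.
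\end{equation}
Each of the next three estimates holds outside an event of probability $C2^{-60k}$.

\emph{Concentration.} Group the squares $Q$ according to their ancestor $P\in\cD_j$, with $j=\lfloor k/4\rfloor$. The average of $\Psi_Q$ over $Q\subset P$ is $C\delta_k^{-1}$-Lipschitz for $\|\cdot\|_{3P}$. Since $k'\sqrt{\tau+a}\le2^{-j}$, Lemmas~\ref{th:avg} and~\ref{th:high}(a) give, for every $q$,
\[
\big\|\overline\Psi_k(t)-\bbE[\overline\Psi_k(t)|\cF_u]\big\|_q\le C\delta_k^{-1}2^{-k/4}2^{k/20}=C2^{-3k/20}.
\]
Taking $q$ large, we get $\overline\Psi_k(t)\le\bbE[\overline\Psi_k(t)|\cF_u]+2^{-k/10}$.

\emph{Switching off the noise.} Let $\tilde\nu:=\sZ_{u+a,t}(\sZ_u*g_a,\cdot)$. By \eqref{eq:gap},
\[
\bbE|\Psi_Q(\sZ_t)-\Psi_Q(\tilde\nu)|\le C\delta_k^{-1}k^2\sqrt{a/\tau}\le C2^{-90k}.
\]
By Markov's inequality, $\bbE[\overline\Psi_k(t)|\cF_u]\le4^{-k}\sum_Q\bbE[\Psi_Q(\tilde\nu)|\cF_u]+2^{-k}$.

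\emph{The conditional mean.} By Lemma~\ref{th:high}(a), Lemma~\ref{th:neg}, \eqref{eq:L2} and a union bound, the centres $x_Q$ of all the squares $Q$ satisfy
\[
\sZ_u(g_{4\tau}^{x_Q})\le2^{k/2},\qquad\sZ_u(g_\tau^{x_Q})\ge2^{-k/2}.
\]
On this $\cF_u$-measurable event, $\mu:=\sZ_u/\sZ_u(g_\tau^{x_Q})$ satisfies \eqref{eq:mu}. Proposition~\ref{th:local} and homogeneity give
\[
\bbE[\Psi_Q(\tilde\nu)|\cF_u]\le Ck^{-p}\big(1+\sZ_u(g_\tau^{x_Q})\big).
\]
Since $4^{-k}\sum_Qg_\tau^{x_Q}\le Cg_1$, these three estimates prove \eqref{eq:fixed}.

We now take a union bound over $t\in2^{-48k}\mathbb Z\cap[1/T,T]$. By Borel--Cantelli and \eqref{eq:mass}, almost surely $\overline\Psi_k(t)=O(k^{-p})$ uniformly over this grid. Since $k'\le2k$, Lemma~\ref{th:time} with $n=k'$ shows that moving $t$ to the nearest grid point changes $\overline\Psi_k(t)$ by at most $C\delta_k^{-1}2^{-k}$. So the bound holds uniformly over $t\in[1/T,T]$.

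Finally, Lemma~\ref{th:time} with $n=k$ gives $d_Q(\sZ_t)\ge\delta_k$ for all $Q$ and $t$, once $k$ is large. Then $\overline\Psi_k(t)$ is exactly the left-hand side of \eqref{eq:adm}. This completes the proof of Theorem~\ref{th:key}.\qed

\appendix

\section{Second moment computations}\label{app:second}

We recall the two-particle semigroup, see \cite{BC98,GQT21} and \cite[Section~2.1]{GT26}. The measure $\bbE\sZ_{0,\tau}^{\otimes2}$ has density $g_{\tau/2}(\bar x-\bar y)\,K_\tau(y_1-y_2,x_1-x_2)$, where bars denote centres of mass and
\begin{equation}\label{eq:K}
K_\tau(w,w')=g_{2\tau}(w-w')+4\pi\iint_{0<u<u'<\tau}g_{2u}(w)\,G(u'-u)\,g_{2(\tau-u')}(w')\,\dd u\,\dd u'.
\end{equation}
Here $G(u)=\int_0^\infty u^{y-1}\rme^{\vartheta y}\,\Gamma(y)^{-1}\dd y$. It satisfies $G(u)\le C/u$ on $(0,T]$, and
\[
\overline G(u):=\int_0^uG=\int_0^\infty\frac{(u\rme^\vartheta)^y}{\Gamma(y+1)}\,\dd y=\frac1{\log(1/u)}+O\Big(\frac1{\log^2(1/u)}\Big)\qquad\text{as }u\downarrow0 .
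\]

\begin{proof}[Proof of Lemma~\ref{th:second}]
For $a,b,\tau\le T$, put $\bar\tau:=a+\tau+b$ and
\[
H(a,\tau,b):=\langle g_{2a},K_\tau g_{2b}\rangle=\frac1{4\pi\bar\tau}+\frac1{4\pi}\iint_{0<u<u'<\tau}\frac{G(u'-u)}{(a+u)(\tau-u'+b)}\,\dd u\,\dd u'.
\]
One of the three lengths $a+u$, $u'-u$ and $\tau-u'+b$ is at least $\bar\tau/3$. Bound the corresponding factor by $C/\bar\tau$ and integrate the other two. This gives
\begin{equation}\label{eq:H}
H(a,\tau,b)\le C\,\ell(a)\,\ell(b)/\bar\tau .
\end{equation}

Both random variables in the lemma are linear in $\mu$. By Minkowski's inequality, we may assume that $\mu$ is a unit mass at a point $y$. Then $g_{\bar\tau/2}(z-y)=4\pi\bar\tau M^2$, so
\[
\bbE[\nu_\tau(\varphi)^2]\le\bbE[\nu_\tau(g_b^z)^2]=4\pi\bar\tau M^2H(a,\tau,b).
\]
With \eqref{eq:H}, this proves \eqref{eq:L2}.

By \eqref{eq:off}, the square of the left-hand side of \eqref{eq:gap} is the difference of two second moments. By the semigroup property, it is obtained by replacing $K_\tau$ with $K_vK_h^\circ K_{v'}$, where $K^\circ$ is the second term of \eqref{eq:K}. This kernel is non-negative, so we may replace $\varphi$ by $g_b^z$. The result is
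\[
(4\pi)^2\,\bar\tau M^2\iint_{0<u<u'<h}H(a,v,u)\,G(u'-u)\,H(h-u',v',b)\,\dd u\,\dd u'.
\]
By \eqref{eq:H} and Cauchy--Schwarz, this is at most
\[
CM^2\,\frac{\bar\tau\,\ell(a)\ell(b)}{(a+v)(b+v')}\;\overline G(h)\int_0^h\ell(u)^2\,\dd u\le CM^2\,\ell(a)\ell(b)\,\ell(h)^2\,\frac h\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:var}]
By \eqref{eq:K},
\[
\Var\sZ_{0,\tau}(\varphi,1)=\int_0^\tau4\pi\|\varphi*g_u\|_{L^2(\R^2)}^2\,\overline G(\tau-u)\,\dd u .
\]
The first factor is $O(1/a)$ for $u\le a$, and it equals $u^{-1}(1+O(a/u))$ for $u\ge a$. The ranges $u\le a$ and $u\ge\tau/2$ thus contribute $O(1/\log\frac1\tau)$. In the remaining range, $\overline G(\tau-u)=1/\log\frac1\tau+O(1/\log^2\frac1\tau)$. The claim follows, since $\log\frac\tau a\le\log\frac1\tau$.
\end{proof}

\section{Auxiliary proofs for the moment bounds}\label{app:moments}

\subsection{Proof of Lemma~\ref{th:high}}

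(a) By \cite[Proposition~3.7]{CSZ25}, we have $\|\sZ_T(\cU_{B(x,\delta)})\|_q\le C\delta^{-\varepsilon}$ for $\delta\le1$. This implies the bound for squares by domination, and then for Gaussians by summing over a grid of squares. It extends to $t\le T$ by Jensen's inequality, because $\sZ_{T-t,T}(1,\varphi)=\bbE[\sZ_T(\varphi)|\cF_{T-t,T}]$.

(b) Let $Z_L(\phi,\psi)$ be the averaged partition function of the directed polymer of length $L$. Let $\phi$ be a probability mass function on $\mathbb Z^2$ with variance $\mathbb D[\phi]$. Suppose that, for some $z_0$,
\[
\sum_z\phi(z)\,\rme^{2|z-z_0|/\sqrt L}\le c_1,\qquad\|\phi\|_\infty\le\frac{c_2}{\mathbb D[\phi]},\qquad\Var Z_L(\phi,1)\le c_3 .
\]
Then \cite[Lemma~5.1 and Theorem~5.2]{CSZ25} give, for even $q$ and all large $L$,
\[
\|Z_L(\phi,\psi)-\bbE Z_L(\phi,\psi)\|_q\le C(q,c_1,c_2,c_3)\,\|\psi\|_\infty\sqrt{\Var Z_L(\phi,1)}.
\]
Apply this in the critical window, with $L\sim\tau N$ and $\phi$ a discretisation of $\varphi$. Since $a\le\tau$, the first two conditions hold with universal constants for large $N$. The variance converges to \eqref{eq:var}, which is uniformly bounded. Letting $N\to\infty$ and using Fatou's lemma proves (b).

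(c) For the mollified equation, the fundamental solution from $y$ to $x$ divided by $g_\tau(x-y)$ is an expectation over Brownian bridges. Translating the two endpoints separately adds an affine function of time to the bridge. The law of the noise is invariant under the corresponding shear. Passing to the limit, the random measure $\sZ_{0,\tau}(\dd y,\dd x)/g_\tau(x-y)$ is stationary on $\R^4$.

Take $\tau=b-h$. The function
\[
(y,x)\longmapsto g_h^w(y)\,g_\tau(x-y)\,g_b^z(x)\big/g_{2b}(z-w)
\]
is a Gaussian density on $\R^4$ whose covariance does not depend on $(w,z)$. Hence the law of $\sZ_{0,\tau}(g_h^w,g_b^z)/g_{2b}(z-w)$ does not depend on $(w,z)$. For $w=z=0$ we apply (b), noting that $\|g_b\|_\infty=2g_{2b}(0)$. This proves (c) when $\mu$ is a point mass, and Minkowski's inequality gives the general case.\qed

\subsection{Proof of Lemma~\ref{th:neg}}

The idea is that of \cite{LX26}, based on \cite{AC15,Che23}; we give the argument for completeness. Let $F$ be a convex Lipschitz function on $\R^N$, and let $W$ be a Brownian motion in $\R^N$. Put $\Phi(\lambda):=\lambda^{-1}\log\bbE\rme^{\lambda F(W_1)}$. For $\lambda>0$, the variational formula of \cite{BD98} gives
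\[
\begin{aligned}
\Phi(\lambda)&=\sup_w\ \bbE\Big[F\Big(W_1+\lambda\int_0^1w\Big)-\frac\lambda2\int_0^1|w|^2\Big],\\
\Phi(-\lambda)&=\inf_w\ \bbE\Big[F\Big(W_1+\int_0^1w\Big)+\frac1{2\lambda}\int_0^1|w|^2\Big],
\end{aligned}
\]
where $w$ ranges over square-integrable adapted drifts. (For Lipschitz $F$ the optimal drift is bounded, and these identities follow directly from It\^o's formula.)

The first line is a supremum of convex functions of $\lambda$. The second is the infimum over $w$ of a function that is jointly convex in $(w,\lambda)$. So $\Phi$ is convex on both half-lines. It extends smoothly across $0$, so it is convex on $\R$. In particular,
\[
\Phi(-q)\ge\Phi(1)-(q+1)\big(\Phi(2)-\Phi(1)\big).
\]
For $X=\rme^{F(W_1)}$ normalised to have mean one, this is the desired inequality.

The inequality therefore holds for normalised finite positive combinations of exponentials of jointly Gaussian variables. By Fatou's lemma, it is preserved under convergence in law when the first two moments converge. For continuous and compactly supported $\psi,\varphi\ge0$, the Feynman--Kac formula exhibits the mollified solution tested against $\psi\otimes\varphi$ as an $L^2$ limit of such combinations. Removing the mollification gives the inequality for the SHF. The general case follows by monotone approximation of $\psi$ and $\varphi$.\qed

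\end{document}
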